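\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\Large\bf Exactly solvable states of the one-component plasma on the pseudosphere for all $0<\beta<4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
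For every inverse temperature $0<\beta<4$ we construct an isometry invariant Gibbs state of the one-component plasma on the hyperbolic plane with density $(4/\beta-1)/4\pi$. We compute its energy, its activity, the law of its electrostatic potential and the screening cloud of a guest charge in closed form.
\medskip

\noindent MSC class: 82B23, 82B21, 60G55, 32G15
\end{abstract}

\section{Introduction}
In this paper we obtain exact results for the system of unit charges $z_j$ with formal Boltzmann weight
\begin{equation}\label{weight}
\exp\Big(-\beta\sum_{j<k}G(z_j,z_k)+\beta n\sum_j\int_\HH G(z_j,w)\,dA(w)\Big),
\end{equation}
where $\HH$ is the hyperbolic plane of curvature $-1$, $G=-\log\tanh(d/2)$ is the Coulomb potential at distance $d$, and $n$ is the density of a neutralizing background. This is the {\em one-component plasma on the pseudosphere} \cite{JT98}; Section~\ref{sec:result} gives \eqref{weight} a precise meaning.

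The two-dimensional one-component plasma has been solved at the determinantal point $\beta=2$, in the plane \cite{Jan81} and on many surfaces, including the pseudosphere \cite{Has98,JT98,FJT03}; see \cite{Bat26} for recent work on a related surface. Whether the infinite system can be solved at other temperatures is an old question, see \cite{Sam04}. We show that, on the pseudosphere, there are solvable states along the whole curve
\begin{equation}\label{curve}
n=\frac1{4\pi}\Big(\frac4\beta-1\Big),\qquad 0<\beta<4 .
\end{equation}
For example, their energy per particle is
\begin{equation}\label{energy}
\mathcal E=\frac1\beta-\frac1{4-\beta}-\frac\pi4\cot\frac{\pi\beta}4-\frac14 .
\end{equation}
The potential at a point is an affine function of the logarithm of a size-biased stable variable of index $\beta/4$. The screening cloud of a guest charge $2/\beta$ is a Gauss hypergeometric function, and its decay rate has a transition at $\beta=8/3$. Our main result, Theorem~\ref{thm}, also determines all polynomial moments of the random holomorphic function whose zeros are the particles.

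\begin{remark}\label{rem:scope}
The flat plasma is not a limit of \eqref{curve}, and we say nothing about it. We do not prove that our state is the only invariant Gibbs state, or that it is the limit of plasmas in large discs. We obtain the contact value of the pair correlation function, but not a closed formula for that function.
\end{remark}

To our knowledge, the exact results previously known for $\beta\neq2$ are sum rules, expansions, and finite-size formulas for even $\beta$. The best rigorous description of the infinite plane system is that of Boursier \& Lebl\'e \cite{BL26}, who prove exponential decay of correlations for $\beta\le2$ and find the two-point function to first order in $\beta$. For the two-component plasma, the thermodynamics was derived from sine-Gordon theory in \cite{ST00}. For $\beta=2/k$, \eqref{curve} is the density of Berman's canonical point processes on closed surfaces \cite{Ber17}.

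Our solution rests on a second order differential equation of the type found in \cite{BPZ84}. As for Selberg integrals \cite{Kan93}, it arises by moving derivatives from the integration variables to external variables. Such Ward identities for the plasma appear in \cite{ZW06}. The step from the differential equation to a shift relation is due to Teschner \cite{Tes95}. It was used for Liouville theory on the pseudosphere by Zamolodchikov \& Zamolodchikov \cite{ZZ01}, and made rigorous on the sphere in \cite{KRV20}. Our model corresponds to imaginary Liouville coupling, for which see \cite{BB21,GS26,Cha26}. The new difficulty is that the required integration by parts has a boundary term at infinity, which is not small for any obvious reason. We remove it by placing the gas on a closed surface of large genus and integrating over the moduli of that surface.

\medskip
\noindent{\bf Plan:} Section~\ref{sec:review} recalls the case $\beta=2$. The result is stated in Section~\ref{sec:result} and proved in Section~\ref{sec:proof}, and Section~\ref{sec:remarks} contains remarks and conjectures. The appendices contain facts on special functions (Appendix~\ref{app:special}), the construction on closed surfaces (Appendix~\ref{app:surfaces}), and estimates and computations (Appendix~\ref{app:details}).

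\medskip
\noindent{\bf Notation:} $\HH$ is the half-plane $y=\Im z>0$ with metric $\mathsf m=|dz|^2/y^2$. The area $dA$, distance $d$ and operators $\nabla,\dv,\Delta$ refer to $\mathsf m$, so $\Delta\log y=-1$. Lebesgue measure is $d^2z$, $B_r(z)$ is a Euclidean disc, and $\partial,\bar\partial$ are Wirtinger derivatives. {\em Invariant} means invariant under $\mathrm{PSL}_2(\R)$. We put
\[
t(z,w)=\Big|\frac{z-w}{z-\bar w}\Big|^2,\qquad G_w=G(\cdot,w)=-\tfrac12\log t(\cdot,w),
\]
so that $-\Delta G_w=2\pi\delta_w$, and
\[
g=\frac\beta4,\qquad \nu=2\pi n=\frac{1-g}{2g}.
\]
Configurations $\X$ are counting measures. We write $\langle\X,\theta\rangle=\int\theta\,d\X$, $\langle u,\theta\rangle=\int u\theta\,dA$ and $x_\pm=\max(\pm x,0)$. The digamma function is $\psi$.

\section{The determinantal case (review)}\label{sec:review}
This section is used only for comparison. For $\beta=2$ and any $n>0$, the pair correlation function of the plasma is $1-(1-t)^{4\pi n+1}$ \cite{Has98,JT98}. The curve \eqref{curve} selects $n=1/4\pi$. By a theorem of Peres \& Vir\'ag \cite{PV05}, the particles are then the zeros of the Gaussian holomorphic function with covariance $\E f(z)\overline{f(w)}=i/(2\pi(z-\bar w))$. For $e^{2u}=y|f|^2$, Gaussian integration gives
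\begin{equation}\label{gauss}
\E e^{2su(z)}=\frac{\Gamma(s+1)}{(4\pi)^s},\qquad
\E e^{2u(z)+2su(w)}=\frac{\Gamma(s+1)}{(4\pi)^{s+1}}\big(1+s-s\,t(z,w)\big).
\end{equation}
The same point process describes the outliers of weakly confined Coulomb gases at $\beta=2$ \cite{BGNW}, where the question of other temperatures is raised.

\section{Result}\label{sec:result}
Let $\Omega\subset L^1_{\rm loc}(\HH)$ be the closed set of functions
\[
u=\log|f|+\nu\log y\qquad(f\not\equiv0\text{ holomorphic}).
\]
If $\X$ is the zero set of $f$, counted with multiplicity, then $\Delta u=2\pi(\X-n\,dA)$. Thus $-u$ is a potential of the particles and the background, and adding a particle at $w$ replaces $u$ by $u-G_w$. A {\em plasma state} is an invariant probability measure on $\Omega$ such that
\begin{equation}\label{gnz}
\E\sum_{w\in\X}T(w,u)=\int_\HH\E\big[e^{\beta u(w)}\,T(w,u-G_w)\big]\,dA(w)
\end{equation}
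for all measurable $T\ge0$. This is the Georgii--Nguyen--Zessin form \cite{NZ79} of the Gibbs property. Part~(a) below expresses $u$ through the particles alone.

Define
\begin{equation}\label{U}
U(s)=K^s\,\frac{\Gamma\big(\frac{s+1}g\big)\,\Gamma(2-g)}{\Gamma\big(\frac1g\big)\,\Gamma(s+2-g)},\qquad
K=\Big(\frac{g\,\Gamma(1+g)}{4\pi\,\Gamma(1-g)}\Big)^{1/(2g)} .
\end{equation}

\begin{theorem}\label{thm}
For every $0<\beta<4$ and $n$ as in \eqref{curve}, there is a mixing plasma state with the following properties.

\noindent(a) The process $\X$ is simple and has intensity $n$. Let $G(R)=-\log\tanh(R/2)$. For each $z$, the limit
\[
V(z)=\lim_{R\to\infty}\int\big(G_z-G(R)\big)_+\,(d\X-n\,dA)
\]
exists in $L^2$, and $e^{\beta u(z)}=\zeta e^{-\beta V(z)}$ almost surely, with activity
\[
\zeta=K^{2g}\exp\big(2\psi(1/g)-2g\,\psi(2-g)\big).
\]

\noindent(b) For $\Re s\ge0$,
\begin{align}
\E e^{2su(z)}&=U(s),\label{one}\\
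\E e^{2u(z)+2su(w)}&=U(s+1)\;{}_2F_1\Big(\frac sg,\,1-\frac1g;\,\frac{s+1}g;\,t(z,w)\Big).\label{two}
\end{align}

\noindent(c) For $s_0=1$, real $s_1,\dots,s_m\ge1$ and distinct $z_0,\dots,z_m$, the function $M=\E\prod_{a=0}^m|f(z_a)|^{2s_a}$ satisfies
\begin{equation}\label{bpz}
g\,\partial_0^2M=\sum_{a=1}^m\frac{s_a\partial_0-\partial_a}{z_a-z_0}M
+\sum_{a=0}^m\Big(\frac{2\nu s_a}{(\bar z_a-z_0)^2}-\frac{s_a\partial_0+\bar\partial_a}{\bar z_a-z_0}\Big)M .
\end{equation}
Equations \eqref{one} and \eqref{bpz} determine all moments $\E\prod_{a=1}^kf(z_a)\overline{f(w_a)}$ by an explicit recursion. If $\beta\ge4/3$, no other plasma state satisfies them.
\end{theorem}

For $\beta=2$, Part~(b) reduces to \eqref{gauss}. If $S$ is a positive stable variable with $\E e^{-\lambda S}=e^{-\lambda^g}$, then $\E S^{-x}=\Gamma(1+x/g)/\Gamma(1+x)$. So \eqref{one} says that $Ke^{-2u(z)}$ has the law of $S$ biased by $S^{g-1}$.

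By \eqref{gnz}, the other particles seen from a particle at $z$ are described by the state biased by $e^{\beta u(z)}$. The energy per particle $\mathcal E$ is half the mean of $V(z)$ in that state. Likewise, fixing a guest charge $q$ at $z$ means biasing by $e^{q\beta u(z)}$.

\begin{corollary}\label{cor}
In the state of Theorem~\ref{thm}:

\noindent(a) The energy per particle is given by \eqref{energy}.

\noindent(b) The $k$-point correlation function divided by $\prod_{a<b}t(z_a,z_b)^{\beta/2}$ tends to $U(k\beta/2)$ as the points merge.

\noindent(c) The particle density around a guest charge $2/\beta$ is
\[
\rho=n\,\frac{2(2-g)}{1+g}\;t\;{}_2F_1\Big(2,\,1-\frac1g;\,2+\frac1g;\,t\Big),\qquad t=\tanh^2(d/2).
\]
As $d\to\infty$, $\rho-n$ is asymptotic to a non-zero multiple of $e^{-2d}$ if $\beta<8/3$, and of $e^{-(8/\beta-1)d}$ if $\beta>8/3$.
\end{corollary}

\section{Proof}\label{sec:proof}
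We fix notation in Section~\ref{sec:defs}, describe the argument in Section~\ref{sec:outline}, and carry it out in Section~\ref{sec:main}.

\subsection{Definitions and preliminary remarks}\label{sec:defs}
We identify a vector field $\xi$ with a complex function, so that $\xi a=2\Re(\xi\,\partial a)$ for real $a$. Write $\mathcal L_\xi\mathsf m=h+\sigma\mathsf m$, with $h$ trace-free and $\sigma=\dv\xi$, and put $\mu=\bar\partial\xi$. Then
\begin{gather}
h(\nabla a,\nabla b)\,dA=8\Re(\mu\,\partial a\,\partial b)\,d^2w,\label{hmu}\\
\Delta(\xi a)=\dv(\xi\,\Delta a)+\dv(h\nabla a).\label{comm}
\end{gather}
The second identity is the Lie derivative of $\Delta a\,dA=d{*}da$.

For $0<\eps\le1$, let $G^\eps$ be the Yukawa potential, $(\eps-\Delta)G^\eps_w=2\pi\delta_w$. It decays like $e^{-\alpha d}$ with $\alpha>1$ (Appendix~\ref{app:special}). For a configuration $\X$ put
\begin{equation}\label{yuk}
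\Phi=\sum_{w\in\X}G^\eps_w,\qquad u=\frac\nu\eps-\Phi,\qquad\text{so that}\quad(\Delta-\eps)u=2\pi\X-\nu .
\end{equation}
A {\em Yukawa state} is an invariant point process of finite intensity satisfying \eqref{gnz} with this $u$ and with $G^\eps$ in place of $G$. Its correlation functions are bounded by the powers of $\lambda=e^{\beta\nu/\eps}$.

When two points move with $\xi$, their interaction changes at the rate
\begin{equation}\label{D}
D(z,w)=(\xi_z+\xi_w)G^\eps(z,w)=\tfrac12\,\partial_dG^\eps\int_{[z,w]}\big(h(\tau,\tau)+\sigma\big),
\end{equation}
where $\tau$ is the unit tangent of the geodesic segment. The geodesic flow preserves the Liouville measure, and hence
\begin{equation}\label{Dint}
\iint|D|\,dA\,dA\le C\int(|h|+|\sigma|)\,dA\cdot\int_0^\infty r\,|\partial_rG^\eps|\sinh r\,dr .
\end{equation}
The last integral is finite since $\alpha>1$.

A {\em test function} has the form $F=\Psi(\langle\X,\theta_1\rangle,\dots,\langle\X,\theta_k\rangle)$, where $\theta_j\in C_c^\infty$ and $\Psi$ is smooth and bounded with bounded gradient. Let $\xi F$ be its derivative when all particles move with $\xi$. The {\em Ward identity} for $\xi$ is the statement that, for all test functions,
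\begin{equation}\label{ward}
\E\,[\xi F+F\cS]=0,\qquad\cS=\sum_{w\in\X}\sigma(w)-\beta\sum_{\{w,w'\}\subset\X}D(w,w').
\end{equation}

We use the Howe--Moore theorem \cite{HM79}: in a unitary representation of $\mathrm{PSL}_2(\R)$, group elements tending to infinity converge weakly to the projection onto the invariant vectors. In particular, ergodic states are mixing.

\subsection{Outline of the proof}\label{sec:outline}
Formally, \eqref{bpz} is the Ward identity of the Coulomb gas for a vector field with a simple pole at $z_0$ which is tangent to $\partial\HH$. Such a field grows exponentially in the metric $\mathsf m$, so its Ward identity does not follow directly from the Gibbs property.

We first construct Yukawa states in which the identity does hold (Proposition~\ref{prop}). On a closed surface, the vector field becomes a deformation of the moduli, and we can integrate by parts in the moduli.

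We then let $\eps\to0$. For a general density, $\cS$ retains a non-local term $\pi^{-1}(1-g-2g\nu)\int\sigma u\,dA$. This term vanishes exactly on the curve \eqref{curve}, and what remains depends only on $f$ near $z_0$. This gives \eqref{bpz}, which we show survives the passage to ergodic components.

Finally, for $m=1$, \eqref{bpz} is a hypergeometric equation. Its boundary values give a shift relation for $\E e^{2su}$, which has only one log-convex solution with the right normalization.

\subsection{Proof of Theorem~\ref{thm}}\label{sec:main}

\subsubsection{Ward identities for the Yukawa gas}
In a disc coordinate $v$ centred at $i$, let
\begin{equation}\label{xi0}
\xi_0=\frac{1-(1-|v|^2)^3}{v}-v^3 .
\end{equation}
Direct differentiation shows that $\dv\xi_0=0$ and $\mathcal L_{\xi_0}\mathsf m=24\Re(dv^2)$. The pointwise norm of this tensor is a constant times $\cosh^{-4}(d(i,\cdot)/2)$.

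\begin{proposition}\label{prop}
For every $0<\eps\le1$ there is a Yukawa state satisfying the Ward identity for $\xi_0$.
\end{proposition}

The proof is in Appendix~\ref{app:surfaces}. From now on we use these states. Fix $z_0\in\HH$, $c\in\C$ and $r<\frac14\Im z_0$. Let $\eta$ be smooth, zero near $0$, and one on $[r/2,\infty)$. Put
\begin{equation}\label{xi}
\xi(w)=\frac{c\,\eta(|w-z_0|)}{w-z_0}+\frac{\bar c}{w-\bar z_0}.
\end{equation}
For this field, $h$ is supported in $\overline{B_{r/2}(z_0)}$.

\begin{lemma}\label{lem:polar}
The Ward identity holds for \eqref{xi}. It remains true if some arguments of $\Psi$ are of the form $\langle u,\theta\rangle$ with $\theta\in C_c^\infty$.
\end{lemma}

\begin{proof}
For a compactly supported field, \eqref{gnz} turns the left side of \eqref{ward} into
\[
\E\int\dv_w\big(\xi(w)\,e^{\beta u(w)}F(\X+\delta_w)\big)\,dA(w)=0 .
\]
By cutting off, \eqref{ward} follows for fields which, together with their covariant derivative, are $O(e^{-2d})$, where $d=d(z_0,\cdot)$. For Killing fields it is invariance. By invariance it also holds for all translates of $\xi_0$.

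Take a disc coordinate $v$ centred at $z_0$. Outside a compact set, \eqref{xi} equals $c'/v-\bar c'v^3$ plus a Killing field. So it is the sum of a real multiple of a translate of $\xi_0$, a Killing field, and a field equal to $c'(1-|v|^2)^3/v$ outside a compact set. The last field is $O(e^{-2d})$. This proves the first claim, and shows that $\sigma$ and its derivatives are $O(e^{-2d})$.

Up to a constant, $\langle u,\theta\rangle=-\langle\X,\vartheta\rangle$ with $\vartheta=\int G^\eps_x\,\theta(x)\,dA(x)$. By \eqref{D}, $\vartheta$ and $\xi\vartheta$ are $O(e^{-\alpha d})$, and $\xi d$ is bounded outside a compact set. The second claim follows by a radial cutoff of $\vartheta$ and dominated convergence.
\end{proof}

\begin{lemma}\label{lem:local}
If $B_r(z_0)$ contains no particle, then $\xi\langle u,\theta\rangle=\langle\dot u,\theta\rangle$, where
\begin{equation}\label{udot}
\dot u(x)=-\xi u(x)+\frac1{2\pi}\int\big[h(\nabla G^\eps_x,\nabla u)+\sigma G_x^\eps\,(\nu-\eps u)\big]dA,
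\end{equation}
and
\begin{multline}\label{S}
\cS=\frac{1-g}{2\pi}\int u\,(\Delta-2)\sigma\,dA-\frac g\pi\int h(\nabla u,\nabla u)\,dA\\
+\frac\eps\pi\int\sigma\Big(gu^2-\frac{1-g}2u\Big)dA .
\end{multline}
The function $(\Delta-2)\sigma$ is supported in $\overline{B_{r/2}(z_0)}$.
\end{lemma}

\begin{proof}
Put $\sigma_0=2\Re\partial\xi$, so that $\sigma=\sigma_0-2\,\xi\log y$. By \eqref{comm},
\begin{equation}\label{curv}
(\Delta-2)\sigma=\Delta\sigma_0-2\dv(h\nabla\log y),\qquad\Delta\sigma_0=8y^2\Re\partial^2\mu .
\end{equation}
This gives the support statement. Integrating it gives $\int\sigma\,dA=0$.

Let $w\notin B_r(z_0)$. By \eqref{comm}, $(\eps-\Delta)D(\cdot,w)=-\eps\sigma G^\eps_w-\dv(h\nabla G^\eps_w)$. Since $D$ is bounded, this gives Hadamard's formula
\begin{equation}\label{had}
2\pi D(x,w)=\int\big[h(\nabla G^\eps_x,\nabla G^\eps_w)-\eps\sigma G^\eps_xG^\eps_w\big]dA .
\end{equation}
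Moving the particles changes $u(x)$ at the rate $-\xi u(x)-\sum_wD(x,w)$, and \eqref{udot} follows.

By \eqref{D}, $D(x,w)\to-\sigma(w)/2$ as $x\to w$. Sum \eqref{had} over all ordered pairs of particles and subtract the diagonal. This gives
\[
\cS=(1-g)\sum_{w\in\X}\sigma(w)-\frac g\pi\int h(\nabla u,\nabla u)\,dA+\frac{g\eps}\pi\int\sigma\Phi^2\,dA .
\]
Now insert $2\pi\sum_w\sigma(w)=\int u\,(\Delta-\eps)\sigma\,dA$ and $\eps\Phi^2=\nu^2/\eps-2\nu u+\eps u^2$. Using $\int\sigma\,dA=0$ and $2g\nu=1-g$, we obtain \eqref{S}.
\end{proof}

\subsubsection{The Coulomb limit}
\begin{lemma}\label{lem:bounds}
For every $q\ge1$ and every compact set $\mathcal K$, the expectations $\E|u(z)|^q$ and $\E\sup_{\mathcal K}e^{qu}$ are bounded uniformly over all Yukawa states with $0<\eps\le1$.
\end{lemma}

The proof is in Appendix~\ref{app:bounds}. By \eqref{yuk}, the particle numbers in compact sets also have bounded moments. Functions which are locally bounded in $L^1$, and whose Laplacians are locally bounded measures, form a precompact set in $L^1_{\rm loc}$. So along a sequence $\eps\to0$ we may assume, by Skorokhod's theorem, that $u$ converges almost surely in $L^1_{\rm loc}$ and $\X$ converges vaguely.

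The limit is invariant and satisfies $\Delta u=2\pi\X-\nu$, so $u\in\Omega$. It obeys the bounds of Lemma~\ref{lem:bounds}. Equation \eqref{gnz} passes to the limit for bounded continuous $T$ with compact support in $w$, because $e^{\beta u}$ is uniformly integrable and $G^\eps_w\to G_w$ in $L^1_{\rm loc}$. Thus the limit is a plasma state.

Next we take the limit in the Ward identity. We use
\begin{equation}\label{F}
F=\chi\,\Psi(\langle u,\theta_1\rangle,\dots,\langle u,\theta_k\rangle),\qquad\chi=\varrho(\langle\X,\vartheta\rangle),
\end{equation}
where $0\le\vartheta\in C^\infty_c$ equals one on $B_r(z_0)$, and $\varrho$ is smooth with $\varrho(0)=1$ and $\varrho=0$ on $[\frac12,\infty)$. When $\chi\ne0$, the disc $B_r(z_0)$ is empty and $(\Delta-\eps)u=-\nu$ there. Interior estimates then give
\[
|\nabla u|\le C\big(1+\|u\|_{L^1(B_r(z_0))}\big)
\]
and $C^1$ convergence on the support of $h$. By Lemma~\ref{lem:bounds}, all terms are uniformly integrable, and those with an explicit factor $\eps$ tend to zero in $L^1$.

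Hence \eqref{ward} holds in the limit for \eqref{F}. There $\xi\chi=\varrho'(\langle\X,\vartheta\rangle)\langle\X,\xi\vartheta\rangle$, and $\dot u$ and $\cS$ are given by \eqref{udot} and \eqref{S} with $\eps=0$. These integrals are evaluated in Appendix~\ref{app:eval}. With $J=f'/f$, the result is
\begin{gather}
\cS=2\Re\Big(c\,\big[(1-g)J'(z_0)-gJ(z_0)^2\big]\Big),\qquad\dot u=\Re(c\Lambda),\label{eval}\\
\Lambda(x)=-\frac{J(x)-J(z_0)}{x-z_0}-\frac{\overline{J(x)}+J(z_0)}{\bar x-z_0}+\frac{2\nu}{(\bar x-z_0)^2}.\label{Lambda}
\end{gather}

\subsubsection{The differential equations}
Let $\cI$ be the $\sigma$-field of invariant events.

\begin{lemma}\label{lem:erg}
In the limit state, \eqref{gnz} and the identity \eqref{ward} for the functions \eqref{F} hold with $\E$ replaced by $\E[\,\cdot\,|\cI]$.
\end{lemma}

The proof is in Appendix~\ref{app:erg}. Now let $z_a,s_a$ be as in Part~(c), and let $r$ be small. Choose $\vartheta=\sum_{a}\vartheta_0((\cdot-z_a)/r)$, where $\vartheta_0\ge0$ is one on the unit disc and vanishes outside the disc of radius $2$. Choose $\theta_a\,dA$ to be a probability measure in $B_r(z_a)$ which is radial about $z_a$ in the Euclidean sense.

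If $\chi\neq0$ or $\xi\chi\ne0$, all the discs $B_r(z_a)$ are empty, so $\log|f|$ and $\Lambda$ are harmonic in them. Therefore
\[
\langle u,\theta_a\rangle=\log|f(z_a)|+\text{const},\qquad\langle\dot u,\theta_a\rangle=\Re\big(c\Lambda(z_a)\big).
\]
By the moment bounds we may take $\Psi$ to be an exponential, so that $F=\chi P$ with $P=\prod_a|f(z_a)|^{2s_a}$.

Let $r\to0$. We have $|\xi\chi|\le Cr^{-2}\sum_a\X(B_{2r}(z_a))$. By \eqref{gnz} and $s_a\ge1$,
\[
\E\big[P\,\X(B_{2r}(z_a))\big]=\int_{B_{2r}(z_a)}\E\big[e^{\beta u(w)}P\big]\prod_bt(z_b,w)^{s_b}\,dA(w)=O(r^4).
\]
So $P\,\xi\chi\to0$ in $L^1$. The remaining terms are $\chi$ times a variable independent of $r$. That variable is bounded by a polynomial in $|f|,|f'|,|f''|$ at the points $z_a$, so it is integrable. Also $\chi\to1$ almost surely. Taking $c=1$ and $c=i$, we obtain
\[
\E\Big[P\Big(\sum_{a=0}^ms_a\Lambda(z_a)+(1-g)J'(z_0)-gJ(z_0)^2\Big)\,\Big|\,\cI\Big]=0 .
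\]
The first term of $\Lambda(z_0)$ is $-J'(z_0)$. Moreover,
\[
s_aJ(z_a)P=\partial_aP,\qquad s_a\overline{J(z_a)}P=\bar\partial_aP,\qquad(J'+J^2)(z_0)P=\partial_0^2P .
\]
This is \eqref{bpz} for $\E[P|\cI]$.

Almost every ergodic component has finite moments as in Lemma~\ref{lem:bounds}. It satisfies \eqref{gnz} for a countable determining class of $T$, and \eqref{bpz} for a countable dense set of $z_a,s_a$. By continuity it satisfies both in general. We fix such a component. It is a mixing plasma state satisfying \eqref{bpz}, and $\E$ refers to it from now on.

\subsubsection{Solution}
Since $\E u$ is constant, $\E\Delta u=0$, and so $\X$ has intensity $n$. Put $\tilde U(s)=\E e^{2su(z)}$. By \eqref{gnz}, $\X$ is simple and
\begin{equation}\label{norm}
\tilde U(2g)=n .
\end{equation}

Let $s\ge1$. By invariance, $\E e^{2u(z_0)+2su(z_1)}=W(t(z_0,z_1))$ for a function $W$ which is smooth on $(0,1)$. For $m=1$, \eqref{bpz} becomes (Appendix~\ref{app:ode})
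\begin{equation}\label{ode}
g\,t(1-t)W''+\big[1+s+(1-s-2g)t\big]W'+2\nu s\,W=0 .
\end{equation}
This is the hypergeometric equation with parameters $(s/g,\,1-1/g;\,(s+1)/g)$. Its second solution is unbounded at $t=0$, while $W(0)=\tilde U(s+1)$. This gives \eqref{two} with $\tilde U$ in place of $U$.

By mixing, $W(t)\to\tilde U(1)\tilde U(s)$ as $t\to1$. Gauss's summation formula \eqref{gsum} then gives
\[
\frac{\tilde U(s+1)}{\tilde U(s)}=\tilde U(1)\,\frac{\Gamma(\frac1g)}{\Gamma(\frac2g-1)}\,\frac{\Gamma(\frac{s+2}g-1)}{\Gamma(\frac{s+1}g)} .
\]
The function $U$ satisfies the same relation up to a constant factor. So $\log(\tilde U/U)$ is the sum of a linear function and a smooth $1$-periodic function on $[1,\infty)$. Now $\log\tilde U$ is convex, and $(\log U)''\to0$ as $s\to\infty$. The periodic function is therefore convex, hence constant.

Both $U$ and $\tilde U$ are holomorphic for $\Re s>0$, continuous for $\Re s\ge0$, and equal to $1$ at $s=0$. Thus $\tilde U(s)=e^{bs}U(s)$ for a real constant $b$. Since
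\[
U(2g)=K^{2g}\,\frac{(1-g)\Gamma(1-g)}{g^2\,\Gamma(1+g)}=n,
\]
\eqref{norm} gives $b=0$. This proves \eqref{one}, and \eqref{two} extends to $\Re s\ge0$ by analyticity.

For Part~(a), let $u_R$ be the mean of $u$ over the hyperbolic circle of radius $R$ about $z$. By Green's formula, the integral defining $V(z)$ equals $u_R-u(z)$. Two independent uniform points on this circle are far apart with probability tending to one. So $u_R\to\E u$ in $L^2$ by mixing. Hence $V=\E u-u$, and $\log\zeta=\beta\,\E u=2g\,U'(0)$.

It remains to prove the last two claims of Part~(c). Let $s_1=s$ be a positive integer and let all other $s_a$ equal one. Then $M$ extends holomorphically to independent variables $z_a$ and $\bar z_a$. In the variables $x=z_0-z_1$ and $z_1$, equation \eqref{bpz} reads
\[
g\,\partial_x^2M+x^{-1}\big((1+s)\partial_x-\partial_1\big)M=\mathcal RM,
\]
where $\mathcal R$ is a first order operator regular at $x=0$. Write $M=\sum_jM_jx^j$. For $j\ge1$, the equation expresses $j\,(g(j-1)+1+s)\,M_j$ through $M_0,\dots,M_{j-1}$ and their derivatives. So $M$ is determined by its restriction to $z_0=z_1$.

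On that set, the complex conjugate of \eqref{bpz} involves $\partial_0$ and $\partial_1$ only through their sum. It therefore determines the restriction, in the same way, from the values at $\bar z_0=\bar z_1$. These values form the moment with one point fewer and $s$ replaced by $s+1$. The recursion ends at $\E|f(z)|^{2k}=U(k)y^{-2\nu k}$.

Finally, multiply $f$ by an independent uniform phase. All joint moments of its values are then known. Stirling's formula gives $U(k)^{1/2k}=O(k^\nu)$. If $\beta\ge4/3$, then $\nu\le1$, and the real and imaginary parts of each value satisfy Carleman's condition. A measure whose one-dimensional marginals are determined by their moments is itself determined by its moments \cite{Pet82}. So the law of $f$ is determined. \qed

\subsubsection{Proof of Corollary~\ref{cor}}
Since $V=\E u-u$,
\[
\mathcal E=\tfrac14\big[(\log U)'(0)-(\log U)'(2g)\big]=\tfrac14\big[\psi(1+g)-\psi(2-g)-1\big].
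\]
This is \eqref{energy} by the reflection formula for $\psi$.

Iterating \eqref{gnz} shows that the $k$-point function is $\prod_{a<b}t(z_a,z_b)^{\beta/2}\,\E\prod_ae^{\beta u(z_a)}$. This gives (b).

By \eqref{gnz}, the density in (c) is $t\,\E e^{2u(z)+\beta u(w)}/U(1)$. Apply \eqref{two} with $s=2g$. At $t=1$ the hypergeometric function equals $(1+g)/(2(2-g))$, and its exponents there are $0$ and $8/\beta-1>1$. The linear term of $\rho$ in $1-t$ cancels. For $\beta<8/3$, Taylor's formula gives
\[
\frac\rho n-1\sim-\frac{2(1-t)^2}{8-3\beta}.
\]
For $\beta>8/3$, the term $(1-t)^{8/\beta-1}$ dominates, and its coefficient is non-zero by the connection formula in Appendix~\ref{app:special}. Finally, $1-t\sim4e^{-d}$. \qed

\section{Concluding remarks}\label{sec:remarks}
\noindent{\bf 1.} Formula \eqref{energy} can be compared with three independent calculations. As $\beta\to0$ it tends to $-1/2$, the Debye--H\"uckel value on the curve \eqref{curve}. At $\beta=2$ it gives $-1/4$, as does the pair correlation function in Section~\ref{sec:review}. As $\beta\to4$ it behaves like $\pi n(1-\pi^2/3)$, which is the first virial term $\frac n2\int G\,(e^{-4G}-1)\,dA$.

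\medskip
\noindent{\bf 2.} We conjecture that our state is the limit, as $N\to\infty$, of the points with density proportional to $\prod_{j<k}|z_j-z_k|^\beta$ on the $N$-fold product of the unit disc. This would answer the question in \cite{BGNW} in that geometry. It would also suggest the tail $(1/\beta-1/4)/(\pi y^2)$ for the density of counter-ions at a charged line, a problem studied in \cite{ST11}.

\medskip
\noindent{\bf 3.} Up to elementary factors, \eqref{bpz} is a level two null vector equation with central charge $1-6(1-g)^2/g$. In \cite{ZZ01}, the two-point function is the solution with a single exponent at $t=1$. Here it is selected by regularity at $t=0$, and the second exponent at $t=1$ produces the transition at $\beta=8/3$. It would be interesting to obtain the pair correlation function from this structure, and to remove the condition $\beta\ge4/3$ in Part~(c).

\appendix
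\section{Special functions}\label{app:special}
The following facts are in \cite[Chapters 14--15]{DLMF}. The Yukawa potential is the Legendre function $G^\eps=Q_{\alpha-1}(\cosh d)$, where $\alpha>1$ and $\alpha(\alpha-1)=\eps$. It satisfies $0<G^\eps\le G$, and $G^\eps\to G$ as $\eps\to0$. For fixed $\eps$, we have $d\,\partial_dG^\eps\to-1$ as $d\to0$, while $G^\eps$ and $\partial_dG^\eps$ are $O(e^{-\alpha d})$ as $d\to\infty$.

For $c-a-b>0$,
\begin{equation}\label{gsum}
{}_2F_1(a,b;c;1)=\frac{\Gamma(c)\Gamma(c-a-b)}{\Gamma(c-a)\Gamma(c-b)} .
\end{equation}
If $c-a-b$ is not an integer, the expansion at $t=1$ is a power series in $1-t$ plus $(1-t)^{c-a-b}$ times a second power series. The latter has leading coefficient $\Gamma(c)\Gamma(a+b-c)/(\Gamma(a)\Gamma(b))$.

\section{Proof of Proposition~\ref{prop}}\label{app:surfaces}
In this appendix $\eps$ is fixed, and constants may depend on it.

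\subsection{A vector field on moduli space}
Let $S$ be a closed hyperbolic surface. The tangent space to moduli space at $S$ consists of the trace-free, divergence-free symmetric tensors $k$, called TT tensors. They are the real parts of holomorphic quadratic differentials, and $\nabla k$ is totally symmetric. They are $L^2$-orthogonal to Lie derivatives of the metric, and their $L^2$ product is the Weil--Petersson metric \cite{Tro92}. Let $dS$ be the corresponding volume.

Consider the space of triples consisting of $S$, a unit tangent vector $e$, and $N$ points of $S$, with the measure $dS\,de\,dA^N$, where $de$ is the normalized Liouville measure. We lift a TT tensor $k$ to this space as follows. The metric varies by $k$, the $N$ points and the base point of $e$ stay fixed, and $\dot e=-\frac12ke$. This motion preserves $dA$ and $de$. So the lift of a vector field on moduli space has the same divergence as the field itself.

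Let $(k_l)$ be a local orthonormal frame with lifts $Y_l$. The field
\[
\cV=\sum_lk_l(e,e)\,Y_l
\]
does not depend on the frame. It varies the metric by $k_e=\sum_lk_l(e,e)k_l$.

Identify the universal cover with $\HH$ so that $e$ becomes the unit vector $e_0$ at $v=0$ in the positive real direction. By the mean value property, there is a constant $c_0>0$ such that $k^0=c_0\,\mathcal L_{\xi_0}\mathsf m$ satisfies $\int_\HH\langle k,k^0\rangle\,dA=k(e_0,e_0)$ for all bounded TT tensors $k$. Unfolding gives
\begin{equation}\label{poinc}
k_e=\sum_{\gamma\in\pi_1S}\gamma^*k^0 .
\end{equation}
If the systole of $S$ is at least $L\ge1$, then orbits are $L$-separated, so
\begin{equation}\label{orbit}
\sum_{\gamma\neq1}e^{-a\,d(w,\gamma w)}\le C_a\,e^{-(a-1)L}\qquad(a>1).
\end{equation}
In particular, $k_e-k^0=O(e^{-L})$ in $C^1$ on every fixed ball, uniformly in $S$ and $e$.

\begin{lemma}\label{lem:div}
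If the systole of $S$ is at least $L\ge1$, then $\int|\dv\cV|\,de\le Ce^{-L}$, with $C$ independent of the genus.
\end{lemma}

\begin{proof}
The computation is of the kind used in \cite{Ahl61,Tro92}. Regard each $k_m$ as a tensor-valued function of the metric, and let $D_lk_m$ be its derivative in the direction $k_l$.

A product of three trace-free symmetric $2\times2$ matrices is trace-free. So the $L^2$ product of trace-free tensors is stationary in TT directions, and orthonormality gives $\langle D_lk_m,k_{m'}\rangle=-\langle k_m,D_lk_{m'}\rangle$. Therefore
\[
\dv Y_l=\sum_m\langle D_mk_l-D_lk_m,k_m\rangle=-\langle k_l,P\rangle,\qquad P=\sum_m(D_mk_m)^\circ,
\]
where $^\circ$ denotes the trace-free part.

Differentiating $\operatorname{tr}k_l=0$ gives $\operatorname{tr}D_lk_l=|k_l|^2$. Also $|k_le|^2=\frac12|k_l|^2$. Hence
\[
Y_l\big(k_l(e,e)\big)=(D_lk_l)(e,e)-|k_le|^2=(D_lk_l)^\circ(e,e).
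\]
Thus $\dv\cV=Q(e,e)$, where $Q$ is the component of $P$ orthogonal to the TT tensors.

Next we differentiate $\dv k=0$ in the direction $k=k_l$. The Christoffel symbols vary by $\frac12\nabla k$, and we find
\[
\dv(D_lk_l)_b=k^{ac}\nabla_ak_{cb}+\tfrac12k^{ac}\nabla_bk_{ac}=\tfrac34\nabla_b|k|^2 .
\]
Subtracting the trace part gives $\dv Q=\frac14dB$, where $B=\sum_l|k_l|^2$.

Let $B_0$ be a constant, and solve $(\Delta-2)\phi=\frac12(B-B_0)$ on $S$. In curvature $-1$ we have $\dv(\nabla^2\phi)^\circ=\frac12d(\Delta-2)\phi$. So $Q-(\nabla^2\phi)^\circ$ is TT and orthogonal to all TT tensors, and hence zero. Consequently
\[
\int_S|Q|^2dA=\frac14\int_S(B-B_0)\,\Delta\phi\,dA\le\frac18\int_S(B-B_0)^2dA .
\]
Finally, $B=2k_e(e,e)+2k_{e'}(e',e')$, where $e'$ is $e$ rotated by $\pi/4$. With $B_0=4k^0(e_0,e_0)$, \eqref{poinc} and \eqref{orbit} give $|B-B_0|\le Ce^{-L}$.
\end{proof}

\subsection{The gas on a random surface}
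For a finite configuration on $S$, let $\X$ be its lift to $\HH$. Let $\mathcal H$ be the sum of $G^\eps(w,w')$ over the $\pi_1S$-orbits of unordered pairs in $\X$. Since $\mathcal H\ge0$,
\[
1\le Z(S)=\sum_{N\ge0}\frac{\lambda^N}{N!}\int_{S^N}e^{-\beta\mathcal H}dA^N\le e^{\lambda|S|},
\]
where $|S|$ is the area.

Let $\omega$ be smooth and non-decreasing, zero on $[0,1]$ and one on $[2,\infty)$. Put $W_L(S)=\prod_\ell\omega(\ell/L)$, the product being over the lengths of the primitive closed geodesics. This function is smooth. By Mumford's theorem it has compact support in moduli space. Put $\mathcal Z(L)=\int W_LZ\,dS$.

Mirzakhani \& Petri \cite{MP19} proved that, for the normalized volume $dS$, the number of primitive closed geodesics of length at most $b$ converges to a Poisson variable with finite mean as the genus tends to infinity. So the probability that the systole exceeds $b$ has a positive limit. Given an integer $j\ge2$, we can therefore choose the genus so large that
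\[
\log\mathcal Z(j)-\log\mathcal Z(j^2)\le2\lambda|S| .
\]
As in Struwe's monotonicity argument \cite{Str88}, there is then $L\in[j,j^2]$ with
\begin{equation}\label{struwe}
-L\,\partial_L\log\mathcal Z(L)\le\frac{2\lambda|S|}{\log j}.
\end{equation}
For this genus and this $L$, let $\E_j$ refer to the probability measure proportional to
\[
\sum_N\frac{\lambda^N}{N!}\,W_L\,e^{-\beta\mathcal H}\,dS\,de\,dA^N .
\]
The lift $\X$, normalized by $e$, is an invariant point process on $\HH$.

Let $F$ be a test function of $\X$. The flow of $\cV$ preserves the diagonals, and $\cV\mathcal H$ is bounded by $CN^2$ for fixed $j$. Differentiating the change of variables along the flow gives
\begin{equation}\label{ibp}
\E_j\big[\cV F+F\,(\dv\cV+\cV\log W_L-\beta\,\cV\mathcal H)\big]=0 .
\end{equation}
We examine the four terms.

$(i)$ The lifted particles move with the field $\xi_S$ determined by $\mathcal L_{\xi_S}\mathsf m=k_e$, $\xi_S(i)=0$ and the symmetry of $\nabla\xi_S(i)$. The field $c_0\xi_0$ satisfies the same conditions with $k^0$. Normal coordinates on a ball depend differentiably on the metric in the $C^1$ norm. So $\xi_S\to c_0\xi_0$ on compact sets, uniformly in $S$ and $e$, and $\E_j|\cV F-c_0\,\xi_0F|\to0$.

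$(ii)$ By Lemma~\ref{lem:div}, $\E_j|\dv\cV|\to0$.

$(iii)$ The length of a closed geodesic varies by $\cV\ell=\frac12\int k_e(\tau,\tau)$. By \eqref{poinc}, $\int|k_e|(x)\,de\le C/|S|$ at every point $x$, so $\int|\cV\ell|\,de\le C\ell/|S|$. Since $\omega'\ge0$,
\[
\E_j|\cV\log W_L|\le\frac C{|S|}\,\E_j\sum_\ell\ell\,\partial_\ell\log\omega(\ell/L)=-\frac C{|S|}\,L\,\partial_L\log\mathcal Z(L).
\]
This tends to zero by \eqref{struwe}.

$(iv)$ Unfolding with \eqref{poinc} gives $\cV\mathcal H=c_0\sum_{\{w,w'\}\subset\X}D(w,w')$, where $D$ is \eqref{D} for $\xi_0$. Pairs of the form $\{w,\gamma w\}$ contribute $o(1)$ in $L^1$, by \eqref{orbit} and the computation behind \eqref{Dint}. The other pairs have intensity at most $\lambda^2\,dA\,dA$. By \eqref{Dint}, the sum is therefore approximated in $L^1$, uniformly for large $j$, by sums of a continuous compactly supported function of pairs.

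On any fixed ball, the $k$-point functions of $\X$ are at most $\lambda^k$ for large $j$. So a subsequence converges in law, with all local moments, to an invariant process obeying the same bounds. On $S$, the conditional intensity at $w$ is
\[
e^{\beta u(w)}\exp\Big(-\frac\beta2\sum_{\gamma\ne1}G^\eps(w,\gamma w)\Big),
\]
and the second factor tends to one uniformly by \eqref{orbit}. The first factor is bounded by $\lambda$. It is approximated in $L^1$, uniformly in $j$, by continuous local functions of $\X$. Thus the limit is a Yukawa state. By $(i)$--$(iv)$, \eqref{ibp} converges to $c_0$ times the Ward identity for $\xi_0$. \qed

\section{Details of the proof in Section~\ref{sec:proof}}\label{app:details}

\subsection{Moment bounds}\label{app:bounds}
We prove Lemma~\ref{lem:bounds}. Constants here do not depend on $\eps$. Let $\kappa(z,w)$ be a smooth probability kernel depending only on $d(z,w)$ and supported in $d<1$. A bar denotes averaging with $\kappa$. Then
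\[
\Delta\bar u=2\pi\bar\X-\nu+\eps\bar u,\qquad 0\le\bar G^\eps\le C .
\]
For fixed $\eps$, we have $\bar u\le\nu/\eps$, and $\bar u$ and its derivatives have moments of all orders.

Let $H$ be non-decreasing and $C^1$, with $H$ and $H'$ of at most polynomial growth at $-\infty$. The vector field $\E[H(\bar u)\nabla\bar u]$ is invariant, hence zero. Taking its divergence gives $\E[H(\bar u)\Delta\bar u]\le0$. By \eqref{gnz}, this reads
\begin{multline}\label{moser}
2\pi\int\kappa(z,w)\,\E\big[e^{\beta u(w)}H\big(\bar u(z)-\bar G^\eps_w(z)\big)\big]dA(w)\\
\le\E\big[(\nu-\eps\bar u(z))\,H(\bar u(z))\big].
\end{multline}

First take $H(x)=e^{qx}$, and put $m_q=\E e^{q\bar u}$. Jensen's inequality gives
\[
2\pi e^{-Cq}m_{q+\beta}\le\nu m_q+1/q .
\]
Since $m_q\le m_{q+\beta}^{q/(q+\beta)}<\infty$, we get $m_q\le C_q$.

Let $\varphi$ be the radial solution of $\Delta\varphi=\eps\varphi$ which equals one at the centre. Its average there satisfies $1\le\bar\varphi\le1+C\eps$. As $\Phi$ is a supersolution, $\bar\Phi\le\bar\varphi\,\Phi$. In terms of $u$ this gives $u\le\bar u_++C$. Hence $\E e^{qu(z)}\le C_q$. Also $\Delta u_+\ge-\nu$, so the sub-mean value inequality and Jensen's inequality bound $\E\sup_{\mathcal K}e^{qu}$.

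For the lower tail, let $\mathcal B$ be the hyperbolic ball of radius $1$ about $z$, and let $u^*$ be the supremum of $u_+$ on the concentric ball of radius $2$. On the larger ball, $u^*-u\ge0$ and $(\eps-\Delta)(u^*-u)\ge-\nu$. The weak Harnack inequality, which in two dimensions holds for every $q<\infty$, gives
\begin{equation}\label{harnack}
\|u^*-u\|_{L^q(\mathcal B)}\le C_q\big(1+\inf_{\mathcal B}(u^*-u)\big).
\end{equation}
In particular, $\bar u_-(z)\le C(1+u^*-u(w))$ for $w\in\mathcal B$. Therefore
\[
e^{\beta u(w)}\big(\bar u_-(z)+C\big)^q\le C_q\,e^{\beta u^*}.
\]
Now \eqref{moser} with $H(x)=-x_-^q$, $q\ge2$, gives $\nu\,\E\bar u_-^q\le C_q\,\E e^{\beta u^*}\le C_q'$. The infimum in \eqref{harnack} is at most $u^*-\bar u(z)$. So $\E\|u\|^q_{L^q(\mathcal B)}\le C_q$, and invariance completes the proof. \qed

\subsection{Evaluation of the integrals}\label{app:eval}
We prove \eqref{eval}. Write $u=\log|f|+\nu a$ with $a=\log y$, and note that $\partial\log|f|=J/2$. The function $\mu$ is radial about $z_0$, with $\int\mu\,d^2w=\pi c$. Hence $\int\mu\phi\,d^2w=\pi c\,\phi(z_0)$ for every $\phi$ holomorphic in $B_r(z_0)$.

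Insert \eqref{curv} in \eqref{S} with $\eps=0$. Integrate by parts, use $1-g=2g\nu$, and complete the square. By \eqref{hmu},
\[
\cS=\frac8\pi\Re\int\mu\Big[\frac{1-g}4J'-\frac g4J^2+g\nu^2\big(\partial^2a+(\partial a)^2\big)\Big]d^2w .
\]
The last term vanishes since $\partial a=1/(w-\bar w)$. This gives the formula for $\cS$.

For $\dot u$, we use that
\[
\mathcal C(x)=\frac1\pi\int\frac{\mu(w)J(w)}{x-w}\,d^2w=c\,\frac{(\eta-1)J(x)+J(z_0)}{x-z_0},
\]
because both sides have $\bar\partial$-derivative $\mu J$ and vanish at infinity. By \eqref{hmu}, the contribution of $\log|f|$ to \eqref{udot} is
\[
\Re\big[-\xi(x)J(x)+\mathcal C(x)-\mathcal C(\bar x)\big].
\]
This gives the first two terms of \eqref{Lambda}. The remaining contribution is
\[
\nu\Big(-\xi a(x)+\frac1{2\pi}\int G_x\,\big(\sigma-\dv(h\nabla a)\big)\,dA\Big).
\]
It is bounded, and it is harmonic by \eqref{comm}. The Green potential vanishes on the real axis, and $\xi a=\Im\xi/y$ has boundary values $\xi'(x)=-2\Re\big(c/(x-z_0)^2\big)$. So this contribution equals $2\nu\Re\big(c/(\bar x-z_0)^2\big)$. \qed

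\subsection{Ergodic components}\label{app:erg}
We prove Lemma~\ref{lem:erg}. Let $\Theta$ be a smooth bounded function, with bounded gradient, of finitely many variables $\langle u,\theta\rangle$. Such functions are dense in $L^2$. For $b\in\R$ and $\delta>0$, put $\Theta_{b,\delta}(u)=\Theta(u(b+\delta\,\cdot))$. By the Howe--Moore theorem, $\Theta_{b,\delta}\to\E[\Theta|\cI]$ weakly in $L^2$ as $\delta\to0$.

Since $G_w$ vanishes on the real axis, $\Theta_{b,\delta}(u-G_w)=\Theta_{b,\delta}(u)+O(\delta)$, locally uniformly in $w$. Apply \eqref{gnz} to $T\,\Theta_{b,\delta}$, with $T$ bounded and compactly supported in $w$, and let $\delta\to0$. This gives the first claim.

For the second, \eqref{eval} shows that near the real axis
\[
\dot u=-\xi u+O\big(y\,(1+|J(z_0)|)\big).
\]
In the coordinate $w$ given by $x=b+\delta w$, the field $\xi$ is $\xi(b)/\delta+\xi'(b)w+O(\delta)$ in $C^1$ on compact sets, where $\xi(b)$ and $\xi'(b)$ are real. Hence, in $L^2$ and locally uniformly in $b$,
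\[
F\,\xi\Theta_{b,\delta}=-F\big(\xi(b)\,\partial_b+\xi'(b)\,\delta\partial_\delta\big)\Theta_{b,\delta}+O(\delta).
\]
Take expectations and integrate against $\phi\in C_c^\infty(\R)$ with $\int\phi\,db=1$. The first term gives
\[
\int(\phi\xi)'(b)\,\E[F\Theta_{b,\delta}]\,db\;\longrightarrow\;\E\big[F\,\E[\Theta|\cI]\big]\int(\phi\xi)'\,db=0 .
\]
In the second, $\delta\partial_\delta\Theta_{b,\delta}$ is a translate of the $L^2$-derivative of $\Theta$ along dilations. That derivative is orthogonal to the invariant functions, so this term also tends to zero. Applying \eqref{ward} to $F\Theta_{b,\delta}$ and averaging over $b$, we obtain
\[
\E\big[(\xi F+F\cS)\,\E[\Theta|\cI]\big]=0
\]
for all $\Theta$, as claimed. \qed

\subsection{The two-point equation}\label{app:ode}
We derive \eqref{ode}. Put $M=\Pi\,W(t)$ with $\Pi=(\Im z_0)^{-2\nu}(\Im z_1)^{-2\nu s}$, and let
\[
p=\frac1{z_1-z_0},\qquad p'=\frac1{\bar z_1-z_0},\qquad q=\frac1{\bar z_0-z_0}.
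\]
Then $t=(p'-q)/(p-q)$. With $A=p'-p$, we have $\partial_0t=tA$, $\partial_0^2t=2p'tA$ and $\partial_0\log\Pi=2\nu q$. The left and right sides of \eqref{bpz}, divided by $\Pi$, are
\begin{gather*}
g\,t^2A^2W''+g\,tA\,(2p'+4\nu q)W'+2\nu q^2W,\\
tA\,(p+p'-sA)W'+2\nu s\,tA\,(p-q)W+2\nu q^2W .
\end{gather*}
Subtract the second from the first and divide by $-tA(p-q)$. Using $A=-(1-t)(p-q)$ and $2g\nu=1-g$, we obtain \eqref{ode}.

\end{document}
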